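\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Rg}{\operatorname{Rg}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\wE}{w^{\mathrm{E}}}

\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bfseries Invasion without coherent structures: steep fronts,\\[3pt] linear determinacy, and the universal logarithmic delay}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
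\end{center}

\begin{abstract}
We study the spreading of localized disturbances into an unstable state in isotropic semilinear parabolic systems on $\R^N$. Assuming only marginal stability of the linearization at the linear spreading speed $c$, with spatial decay rate $\eta$, we prove a dichotomy for every bounded solution. Either the solution stays within a bounded distance of the ball of radius $ct-\frac{N+2}{2\eta}\log t$ and has a universal leading edge, or a sequence of its translates converges to a \emph{steep front}, a generalized pushed front. When there are no steep fronts, this radius gives the front position up to $\rmO(1)$, in almost every direction, for generic initial data. We need no comparison principle, no traveling wave, no stability in the wake, and no smallness of the data. We apply the result to the complex Ginzburg--Landau equation, for all parameter values in one and two dimensions, and confirm the logarithmic corrections to position and phase predicted for fronts that generate chaos. We also determine the radius of a cancer stem cell driven tumor in every dimension.
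\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state grows and spreads. The physics literature sorts the resulting invasion processes into two classes \cite{vS}. A \emph{pulled} front moves at the speed $c$ predicted by the linearization, and in one dimension it lags behind $ct$ by $\frac{3}{2\eta}\log t$, where $\eta$ is the decay rate of its leading edge. This prediction is expected to fail only when the equation has a nonlinear front with a steeper tail, a \emph{pushed} front. The same picture is expected whether the front leaves behind a constant state, a periodic pattern, or chaos \cite{EvS,SSES,ESS}.

With a comparison principle, much of this is known. The logarithmic delay for the Fisher--KPP equation is due to Bramson \cite{Bramson} and, in $\R^N$, to G\"artner \cite{Gartner}; see \cite{HNRR,RRR} for PDE proofs and refinements, and \cite{LMN,Giletti} for the role of steepness. Positivity can sometimes replace comparison, as in the nonlocal Fisher--KPP equation \cite{BHR}. Without any order structure, Avery and Scheel \cite{AS} and Avery \cite{Av} proved that marginally stable pulled fronts are selected, and Avery, Carter and de Rijk \cite{ACR} recently proved selection of pushed pattern-forming fronts. These three results are one-dimensional and local. They require a traveling front with a stable wake and known spectrum, and initial data close to it. Avery's study \cite{Tumor} of a two-component tumor model illustrates the cost: the hypotheses are verified in a singular limit, and the conclusion covers specially constructed data. When the front is chaotic, there is no traveling wave to start from.

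Here we establish the pulled--pushed alternative directly for the Cauchy problem
\begin{equation}\label{e:main}
u_t=\mathcal P(\Delta)u+g(u),\qquad x\in\R^N,\quad u(x,t)\in\F^d,\quad \F\in\{\R,\C\}.
\end{equation}
The polynomial $\mathcal P(s)=\sum_{l=0}^m\mathcal P_ls^l$ has coefficients in $\F^{d\times d}$, with $m\ge1$, and the eigenvalues of $(-1)^m\mathcal P_m$ have negative real part. The nonlinearity is locally Lipschitz, with $g(u)=\rmO(|u|^2)$ as $u\to0$. Reaction--diffusion systems correspond to $m=1$.

\paragraph{Summary of main results.} We find that the only way for a bounded solution to outrun the Bramson--G\"artner position is through a \emph{steep front}. This is an entire solution, not necessarily a traveling wave, whose tail is bounded by $Ce^{-\eta(x\cdot\e-ct)}$ in the past (Theorem~\ref{t:dich}). If there are no steep fronts, generic solutions attain that position (Theorem~\ref{t:select}). Linear determinacy and the logarithmic delay thus reduce to a Liouville property, which can be checked without understanding the wake. We check it by an energy estimate for the complex Ginzburg--Landau equation (Theorem~\ref{t:cgl}), and by a sign argument for the tumor model (Theorem~\ref{t:tumor}).

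\subsection{Rigorous results}

Our one standing assumption concerns the linearization at $u=0$.

\begin{hyp}[Linear marginal stability]\label{h:lin}
There are $c,\eta>0$ such that the eigenvalues of
\[
\mathcal P\big((ik-\eta)^2\big)+c(ik-\eta)I,\qquad k\in\R,
\]
have negative real part, with finitely many exceptions $i\omega_j$ at $k=k_j$, where the pairs $(k_j,\omega_j)\in\R^2$, $j=1,\dots,J$, are distinct and $J\geq1$. Each exception is algebraically simple and continues as $i\omega_j-D_j(k-k_j)^2+\rmO(|k-k_j|^3)$, with $\Re D_j>0$.
\end{hyp}

For $J=1$ and $k_1=\omega_1=0$ this is the first of the four hypotheses of \cite{Av}. We drop the other three, and we allow oscillatory instabilities. Let $P_j$ be the spectral projection belonging to $(k_j,i\omega_j)$, and set
\[
\nu_j=-\eta+ik_j,\qquad p=\frac{N+2}{2},\qquad \sigma(t)=ct-\frac p\eta\log t,\qquad \vartheta_j(t)=\omega_jt-\frac{pk_j}{\eta}\log t .
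\]

\begin{defi}[Localized initial data]
Fix $0<\mu<\frac12$ and write $\jb{x}=(1+|x|^2)^{1/2}$. The space $\mathcal X$ is the completion of the compactly supported continuous functions $\R^N\to\F^d$ in the norm
\[
\|u_0\|=\sup_x\ \jb{x}^{\frac{N+3}2+\mu}e^{\eta|x|}|u_0(x)|.
\]
\end{defi}

For $N=1$ this is the weight used in the leading edge in \cite{AS,Av}.

\begin{defi}[Front position]
Let $\gamma=\frac34\eta$. The \emph{radius} $R(t)$ of a solution is the smallest number such that $|u(x,t)|\le e^{-\gamma(|x|-R(t))}$ for all $x$. Its \emph{position at level $\kappa$} in the direction $\e\in S^{N-1}$ is $r_\kappa(\e,t)=\sup\{r\geq0:|u(r\e,t)|\ge\kappa\}$.
\end{defi}

\begin{defi}[Steep front]
A \emph{steep front} is a bounded solution $U\not\equiv0$ of \eqref{e:main} on $\R^N\times\R$ such that, for some $\e\in S^{N-1}$ and $C>0$,
\[
|U(x,t)|\le Ce^{-\eta(x\cdot\e-ct)}\qquad\text{for all }x\in\R^N,\ t\le0 .
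\]
\end{defi}

Pushed traveling fronts are steep. A pulled front, whose tail is $ze^{-\eta z}$, is not. Fronts at the transition between the two have tail $e^{-\eta z}$ and are steep. They must be included, since their logarithmic delay is smaller \cite{Giletti}.

\begin{thm}[Pulled--pushed dichotomy]\label{t:dich}
Assume Hypothesis~\ref{h:lin}. Let $u$ be a bounded solution of \eqref{e:main} on $\R^N\times[0,\infty)$ with $u_0\in\mathcal X$. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] We have $R(t)\le\sigma(t)+C$ for $t\ge1$, and there are continuous amplitudes $a_j:S^{N-1}\to\Rg P_j$ such that
\begin{equation}\label{e:edge}
e^{\eta z}\,u\big((\sigma(t)+z)\e,t\big)=z\sum_{j=1}^Ja_j(\e)\,e^{i(k_jz+\vartheta_j(t))}+\rmO\big(1+t^{-\mu/4}z^3\big),
\end{equation}
uniformly in $z\ge0$, $t\ge2$ and $\e$. If some $a_j(\e)\neq0$, then for every sufficiently small $\kappa>0$,
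\begin{equation}\label{e:pos}
r_\kappa(\e,t)=ct-\frac{N+2}{2\eta}\log t+\rmO(1),\qquad t\to\infty,
\end{equation}
uniformly on compact sets of such directions.
\item[(ii)] There are $t_n\to\infty$ and $x_n$, with $|x_n|-\sigma(t_n)\to\infty$, such that $u(x_n+\cdot,t_n+\cdot)$ converges locally uniformly to a steep front $U$.
\end{enumerate}
If $\limsup_{t\to\infty}R(t)/t>c'>c$, then (ii) holds with a front that is strictly faster and steeper: for some $\eta'>\eta$,
\begin{equation}\label{e:pushed}
|U(x,t)|\le Ce^{-\eta'(x\cdot\e-c't)},\qquad t\le0 .
\end{equation}
\end{thm}

Amplitudes can vanish. For example, if $g$ is odd and $u_0$ is odd in $x_1$, then $u$ vanishes on a hyperplane for all time. The next result shows that vanishing is exceptional.

\begin{thm}[Selection in the absence of steep fronts]\label{t:select}
Assume Hypothesis~\ref{h:lin}. Let $\mathcal U\subset\mathcal X$ be open and bounded. Suppose that all solutions with data in $\mathcal U$ take values in a compact set $\mathcal K$, and that there is no steep front with values in $\mathcal K$. Then, for every $j$:
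\begin{enumerate}
\item[(a)] Alternative (i) holds for all $u_0\in\mathcal U$, with uniform constants in the bound on $R$ and in \eqref{e:edge}. The map $u_0\mapsto a_j\in C(S^{N-1})$ is continuous.
\item[(b)] For every $\delta>0$, the data for which $\{\e:a_j(\e)=0\}$ has measure less than $\delta$ form an open dense subset of $\mathcal U$. Hence \eqref{e:pos} holds in almost every direction on a residual set of data. If $N=1$, it holds in both directions on an open dense set.
\item[(c)] If $0\in\mathcal U$ and $\psi\in\mathcal X$, then for $u_0=\epsilon\psi$ and $\epsilon\downarrow0$, uniformly in $\e$,
\[
a_j(\e)=C_j\,\epsilon|\log\epsilon|\Big(P_j\int e^{-\nu_jx\cdot\e}\psi(x)\,dx+\rmo(1)\Big),
\]
where $C_j\neq0$ depends only on $\mathcal P$ and $N$.
\end{enumerate}
\end{thm}

Part (c) gives an explicit test for small disturbances. For the Fisher--KPP equation on the line it agrees with \cite{MRR}. The absence of steep fronts persists under perturbation of $g$; see Proposition~\ref{p:robust}.

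Our main application is the complex Ginzburg--Landau equation
\begin{equation}\label{e:cgl}
u_t=(1+i\beta_1)\Delta u+u-(1+i\beta_3)|u|^2u,\qquad u\in\C,
\end{equation}
whose invasion fronts are observed to generate chaos in part of the parameter plane \cite{NB,vS}. It satisfies Hypothesis~\ref{h:lin} with $J=1$ and, dropping the index,
\[
c=2\sqrt{1+\beta_1^2},\qquad \eta=(1+\beta_1^2)^{-1/2},\qquad k=\beta_1\eta,\qquad \omega=\beta_1,\qquad D=1+i\beta_1 .
\]

\begin{thm}[Ginzburg--Landau invasion]\label{t:cgl}
Let $\beta_1,\beta_3\in\R$ and $N\le3$. If $N=3$, assume $|\beta_1|<\sqrt8$. Then the hypotheses and conclusions of Theorem~\ref{t:select} hold for \eqref{e:cgl} on every ball $\mathcal U\subset\mathcal X$.

If in addition $|\beta_3|<\sqrt3$, then \eqref{e:cgl} has a unique bounded solution $e^{i\omega t}Q(x_1-ct)$ with $Q(z)=(z+\rmO(1))e^{\nu z}$ as $z\to\infty$. Let $u_0\in\mathcal X$, and where $a(\e)\ne0$ write $a(\e)=e^{i\varphi(\e)-\nu x_\infty(\e)}$ with $\varphi,x_\infty$ real. Then
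\[
\lim_{t\to\infty}e^{-i(\vartheta(t)+\varphi(\e))}\,u\big((\sigma(t)+x_\infty(\e)+z)\e,t\big)=Q(z),
\]
uniformly for $z$ bounded below and $\e$ in compact subsets of $\{a\ne0\}$.
\end{thm}

For $N=1$, Ebert, Spruijt and van Saarloos \cite{ESS} bounded the speed of these fronts above by $c$. The logarithmic corrections to position and phase of incoherent fronts were derived by matched asymptotics in \cite{SSES,ESS}, and to our knowledge had not been proved. For $\beta_1=\beta_3=0$, the profile $Q$ is the real critical front. The review \cite[Section 1.2]{AHS} records the conjecture that most complex step-like data select this front, up to a rotation. With the following remark, Theorem~\ref{t:cgl} proves this in the frame of the front.

\begin{remark}
For $N=1$, the results and proofs apply to step-like data. Keep only $\e=1$, replace $|x|$ by $x$ in the definition of $R$ and by $\max(x,0)$ in the weight, and let $\mathcal X$ be the closure of the bounded continuous functions that vanish for large $x$.
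\end{remark}

Finally, we return to the model of \cite{Tumor} for cancer stem cells $u$ and tumor cells $v$, now posed in $\R^N$:
\begin{equation}\label{e:tumor}
u_t=\Delta u+(1-u-v)u,\qquad v_t=\Delta v+\varepsilon^{-1}\big[(1-u-v)((1-\varepsilon)u+v)-\alpha v\big].
\end{equation}

\begin{thm}[Tumor radius]\label{t:tumor}
Let $0<\varepsilon<1$, $\alpha>0$ and $\alpha\neq1-\varepsilon$. Let $u_0,v_0\ge0$ be continuous and compactly supported, with $u_0+v_0\le1$ and $u_0\not\equiv0$. Then, for small $\kappa>0$ and uniformly in $\e$, the solution $(u,v)$ satisfies
\[
r_\kappa(\e,t)=ct-\frac{N+2}{c}\log t+\rmO(1),\qquad c=2\sqrt{\max\{1,(1-\alpha)/\varepsilon\}} .
\]
\end{thm}

The cell type that sets the outer speed therefore changes at $\alpha=1-\varepsilon$. This agrees to first order in $\varepsilon$ with the threshold $1/(1+\varepsilon)$ proposed in \cite{Tumor}.

\paragraph{Outline.} Section~\ref{s:frame} reduces Theorem~\ref{t:dich} to three propositions. Section~\ref{s:lin} contains the linear estimates, and Section~\ref{s:nonlin} proves the propositions. Section~\ref{s:amp} proves Theorem~\ref{t:select}. In Section~\ref{s:liou} we exclude steep fronts and prove Theorems~\ref{t:cgl} and~\ref{t:tumor}. Section~\ref{s:disc} discusses what remains open.

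\section{Front selection via steepness}\label{s:frame}

The proof of Theorem~\ref{t:dich} has three steps.
\begin{enumerate}
\item In the weighted comoving frame, treat the nonlinearity as a source of unknown sign concentrated near the front.
\item Reflect the solution across the front. Recent sources then contribute only $\rmO(e^{-\eta z})$ to the tail, so any term $ze^{-\eta z}$ comes from the distant past.
\item At times when the front sets a record lead over $\sigma(t)$, the distant past is negligible. A limit along these times is a steep front.
\end{enumerate}
The view of a pulled front as an absorbing boundary comes from \cite{Bramson,EvS,HNRR}, and the use of moments of the nonlinear term is close to \cite{BBD}. Deriving bounds from Liouville theorems is a classical device in blow-up theory \cite{PQS}.

We call a family of solutions on $\R^N\times[0,\infty)$ \emph{admissible} if $|u|\le M$ and $0<\|u_0\|\le M$ for a common $M$. Constants $C,\delta>0$ may change from line to line and are uniform over the family and over $\e$. Set
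\[
X(t)=R(t)-ct,\qquad q=p-\tfrac14,\qquad \theta=\mu/4 .
\]

\begin{prop}[Delay or steep limit]\label{p:delay}
For an admissible family, at least one of the following holds.
\begin{enumerate}
\item[(a)] With $\epsilon=\|u_0\|$ and $\ell=2+|\log\epsilon|$, all members satisfy, for $t\geq0$,
\begin{align}
e^{\eta X(t)}&\le C\epsilon\,\ell^{1/2}(1+t)^{-q},\label{e:first}\\
e^{\eta X(t)}&\le C(1+t)^{-p}.\label{e:second}
\end{align}
\item[(b)] There are members $u_n$, times $t_n\to\infty$ and points $x_n$ such that $u_n(x_n+\cdot,t_n+\cdot)$ converges locally uniformly to a steep front. If the family has only one member, then also $|x_n|-\sigma(t_n)\to\infty$.
\end{enumerate}
\end{prop}

\begin{prop}[Leading edge]\label{p:edge}
If an admissible family satisfies \eqref{e:second}, then \eqref{e:edge} holds uniformly over the family, with continuous $a_j:S^{N-1}\to\Rg P_j$.
\end{prop}

\begin{prop}[Faster invasion]\label{p:fast}
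If an admissible solution has $\limsup R(t)/t>c'>c$, then alternative (ii) holds with \eqref{e:pushed}.
\end{prop}

Indices with the same $k_j$ belong to distinct eigenvalues of one matrix. By linear independence and translation, therefore,
\begin{equation}\label{e:indep}
\max_{z_0\le z\le z_0+1}\Big|\sum_jv_je^{ik_jz}\Big|\ge\delta\max_j|v_j|\qquad\text{for all }z_0\in\R,\ v_j\in\Rg P_j .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
The case $u_0=0$ is trivial. Otherwise apply Proposition~\ref{p:delay} to $\{u\}$. Case (b) is alternative (ii). In case (a), estimate \eqref{e:second} gives $R\le\sigma+C$, and with it the upper bound in \eqref{e:pos}. Proposition~\ref{p:edge} gives \eqref{e:edge}. Suppose some $a_j(\e)\ne0$ and fix $z_0$ large. By \eqref{e:edge} and \eqref{e:indep}, for every large $t$ there is $z\in[z_0,z_0+1]$ with
\[
e^{\eta z}|u((\sigma(t)+z)\e,t)|\ge\delta z_0\max_j|a_j(\e)|-C\ge1 .
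\]
This is the lower bound in \eqref{e:pos}. The alternatives exclude each other, because $R\le\sigma+C$ forces any limit as in (ii) to vanish. The last assertion is Proposition~\ref{p:fast}.
\end{proof}

\section{Linear estimates in the leading edge}\label{s:lin}

Solutions are understood in the mild sense. We use two standard facts about parabolic systems \cite{Eid}. First, the kernel of $e^{t\mathcal P(\Delta)}$ has norm at most $C_be^{C_bt}$ in $L^1(e^{b|x|}dx)$, for every $b\geq0$. Second, uniformly bounded solutions of \eqref{e:main} are uniformly equicontinuous for $t\ge1$.

Given $\e$, rotate coordinates so that $\e=\e_1$, and write $x=(x_1,y)$. If $N=1$, the variable $y$ is absent. The functions
\[
w(x,t)=e^{\eta x_1}u(x+ct\e_1,t),\qquad F(x,t)=e^{\eta x_1}g\big(u(x+ct\e_1,t)\big)
\]
satisfy $w_t=Lw+F$, where $L$ has the symbol
\[
L(\xi)=\mathcal P\big((i\xi_1-\eta)^2-|\xi'|^2\big)+c(i\xi_1-\eta)I,\qquad \xi=(\xi_1,\xi').
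\]
Let $G(x,t)$ be the kernel of $e^{tL}$, and let $E_j(x_1,t)=e^{i(k_jx_1+\omega_jt)}$.

\subsection{The Green's function}

Isotropy makes transverse modes stable; compare \cite{HS}.

\begin{lemma}\label{l:symbol}
For $\xi'\ne0$, the eigenvalues of $L(\xi)$ have negative real part. The eigenvalue $i\omega_j$ continues to an eigenvalue of $L(k_j\e_1+\xi)$ of the form
\[
\lambda_j(\xi)=i\omega_j-D_j\xi_1^2-D_j'|\xi'|^2+\rmO(|\xi|^3),\qquad D_j'=-\frac{c}{2\nu_j},\quad\Re D_j'>0 .
\]
\end{lemma}

\begin{proof}
Let $s(\nu)$ be the largest real part of an eigenvalue of $\mathcal P(\nu^2)$. It is the logarithm of the spectral radius of the holomorphic function $e^{\mathcal P(\nu^2)}$, and is therefore subharmonic \cite{Ves}. In the strip $|\Re\nu|\le\eta$ it tends to $-\infty$ at infinity. On the boundary $s\le c\eta$, by Hypothesis~\ref{h:lin} and evenness. Hence $s<c\eta$ in the open strip. If $\xi'\ne0$ and $\nu^2=(i\xi_1-\eta)^2-|\xi'|^2$, the identity $2(\Re\nu)^2=|\nu^2|+\Re\nu^2$ gives $|\Re\nu|<\eta$. This proves the first claim.

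The critical eigenvalue of $\mathcal P(\nu^2)$ is analytic near $\nu_j$, with derivative $-c$ at $\nu_j$. Substituting $\nu=\nu_j+i\xi_1-|\xi'|^2/(2\nu_j)+\rmO(|\xi|^3)$ gives the expansion.
\end{proof}

Let $\Gamma_j$ be the Gaussian with Fourier transform $\exp(-D_j\xi_1^2-D_j'|\xi'|^2)$.

\begin{lemma}\label{l:green}
Let $K>0$. For $0<t\le1$ we have $|G|\le Ct^{-N/2m}\jb{t^{-1/2m}x}^{-K}$. For $t\ge1$,
\[
G=\sum_jE_jG_j+\rmO\big(e^{-\delta t}\jb{x}^{-K}\big),\qquad G_j(x,t)=t^{-N/2}\Phi_j\big(x/\sqrt t,\,t^{-1/2}\big).
\]
Here $h\mapsto\Phi_j(\cdot,h)$ is smooth from $[0,1]$ into the Schwartz space, and $\Phi_j(\cdot,0)=\Gamma_jP_j$.
\end{lemma}

\begin{proof}
For $t\le1$, the polynomials $tL(t^{-1/2m}\xi)$ have bounded coefficients and a fixed stable principal part. Their exponentials are bounded in the Schwartz space, which gives the first estimate.

Let $P_j(\xi)$ be the spectral projection for $\lambda_j(\xi)$. Choose a cutoff $\chi$, equal to one near $0$, with support so small that $\Re\lambda_j\le-\delta|\xi|^2$ there. Let $\Phi_j(\cdot,h)$ be the inverse Fourier transform of
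\begin{equation}\label{e:Phi}
\chi(h\xi)\exp\big(h^{-2}(\lambda_j(h\xi)-i\omega_j)\big)P_j(h\xi).
\end{equation}
By Taylor's formula the exponent is smooth up to $h=0$, and its derivatives grow at most polynomially in $\xi$. Its real part is at most $-\delta|\xi|^2$. This gives the properties of $\Phi_j$. By Lemma~\ref{l:symbol} and parabolicity, the Fourier transform of $G-\sum E_jG_j$ and each of its derivatives are $\rmO(e^{-\delta t\jb{\xi}^{2m}})$ for $t\ge1$.
\end{proof}

Since $\partial_1\Gamma_j=-x_1\Gamma_j/(2D_j)$, expanding $\Phi_j$ in $h$ gives
\begin{equation}\label{e:dG}
\partial_1G_j(x,t)=t^{-p}\big[x_1\mathcal A_j(x/\sqrt t)+\mathcal B_j(x/\sqrt t,t^{-1/2})\big],\qquad \mathcal A_j=-\frac{\Gamma_jP_j}{2D_j},
\end{equation}
with $\mathcal B_j$ smooth into the Schwartz space. Set $A_j=\mathcal A_j(0)$ and $B_j=\mathcal B_j(0,0)$. By \eqref{e:Phi}, $B_j$ is a linear combination of $P_j$ and first derivatives of $P_j(\xi)$ at $0$. Differentiating $P_j(\xi)^2=P_j(\xi)$, we find
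\begin{equation}\label{e:B}
(I-P_j)B_j(I-P_j)=0 .
\end{equation}

\subsection{Reflection across the front}

We need a version of odd reflection that annihilates all critical modes. Let $\mathcal V$ be the span of the scalar functions $e^{ik_jz}$. Evaluations at points of $(-\infty,0]$ span its dual. So there are finitely many $r_l\ge0$ and $\phi_l\in\mathcal V$ with $v=\sum_lv(-r_l)\phi_l$ for all $v\in\mathcal V$. For $Y\in\R$ and $z\ge0$ define, acting in the variable $x_1$,
\[
(S_Yf)(z)=f(Y+z)-\sum_l\phi_l(2z)f(Y-z-r_l).
\]
If all $k_j=0$, we may take $S_Yf(z)=f(Y+z)-f(Y-z)$. The $\phi_l$ are bounded, and
\begin{equation}\label{e:interp}
\sum_l\phi_l(2z)e^{ik_j(Y-z-r_l)}=e^{ik_j(Y+z)} .
\end{equation}
Consequently, for $f(x_1)=e^{ik_jx_1}b(x_1)$,
\begin{equation}\label{e:S}
(S_Yf)(z)=\sum_l\phi_l(2z)e^{ik_j(Y-z-r_l)}\big[b(Y+z)-b(Y-z-r_l)\big].
\end{equation}
With $H(z,\zeta,y,t)=S_0[G(\cdot-\zeta,y,t)](z)$ we have
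\[
S_Y[G(t)*f](z,y)=\int H(z,x_1'-Y,y-y',t)f(x')\,dx' .
\]

\begin{lemma}[Reflected kernel]\label{l:H}
For $z\ge0$ and $t\ge1$,
\begin{equation}\label{e:H1}
|H(z,\zeta,y,t)|\le C\jb{z}^2t^{-(N+1)/2}\min\{1,\jb{\zeta}t^{-1/2}\}.
\end{equation}
Moreover, there are functions $\Omega_z\geq0$ such that for all $t>0$,
\begin{equation}\label{e:H2}
|H(z,\zeta,y,t)|\le\jb{\zeta}^5\,\Omega_z(y,t),\qquad \sup_{z\ge0}\int_0^\infty\!\!\int\Omega_z\,dy\,dt<\infty .
\end{equation}
\end{lemma}

\begin{proof}
For $t\le1$ take $\Omega_z=Ct^{-N/2m}\jb{t^{-1/2m}y}^{-N}$, whose integral in $y$ is $Ct^{-1/2m}$. For $t\ge1$, the exponentially small remainder in Lemma~\ref{l:green} satisfies both bounds. By \eqref{e:S} it remains to estimate
\begin{equation}\label{e:diff}
G_j(z-\zeta,y,t)-G_j(-z-r_l-\zeta,y,t).
\end{equation}
Formula \eqref{e:dG} gives $|\partial_1G_j|\le Ct^{-(N+1)/2}\min\{1,\jb{x_1}t^{-1/2}\}$. The interval between the two arguments has length at most $C\jb z$, and on it $\jb{x_1}\le C\jb z\jb\zeta$. This proves \eqref{e:H1}.

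Now let $\Theta(z)=\jb zt^{-p}\jb{z/\sqrt t}^{-3}\jb{y/\sqrt t}^{-N}$. Then $|\partial_1G_j(x_1,y,t)|\le C\Theta(x_1)$ and $\Theta(\pm z+\zeta)\le C\jb\zeta^4\Theta(z)$. So \eqref{e:diff} differs from $G_j(z,y,t)-G_j(-z,y,t)$ by at most $C\jb\zeta^5\Theta(z)$. The part of $\Phi_j(x,h)$ that is odd in $x_1$ vanishes both at $h=0$ and at $x_1=0$, so it is $\rmO(h|x_1|\jb x^{-K})$. Hence $|G_j(z,y,t)-G_j(-z,y,t)|\le C\Theta(z)$. We take $\Omega_z=C\Theta(z)+Ce^{-\delta t}\jb y^{-N}$, and note that
\[
\int_1^\infty\!\!\int\Theta(z)\,dy\,dt=C\jb z\int_1^\infty(t+z^2)^{-3/2}dt=2C. \qedhere
\]
\end{proof}

\section{Locating the front}\label{s:nonlin}

Throughout this section solutions belong to an admissible family. Since $|g(u)|\le C|u|$, Gronwall's inequality with weight $e^{\gamma|x|}$ gives $e^{\gamma R(t)}\le Ce^{Ct}\|u_0\|$. In particular,
\begin{equation}\label{e:apriori}
R(t)\le C(1+t),\qquad e^{\eta X(t)}\le Ce^{Ct}\|u_0\| .
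\end{equation}
The average of $e^{\eta(x_1-|x|)}$ over the sphere $|x|=r$ is $\rmO(\jb r^{-(N-1)/2})$. Hence $w_0=e^{\eta x_1}u_0$ satisfies
\begin{equation}\label{e:data}
\sup|w_0|+\int\jb x^{1+2\theta}|w_0|\,dx\le C\|u_0\| .
\end{equation}

\subsection{Recent sources and steep limits}

\begin{lemma}[Localization of the source]\label{l:source}
If $Y\ge X(s)$, then
\[
|F(x,s)|\le Ce^{\eta Y}\exp\Big(-\delta|x_1-Y|-\frac{\delta|y|}{\sqrt{1+s}}\Big).
\]
\end{lemma}

\begin{proof}
For $\delta\le\eta$ the right side is nondecreasing in $Y$, so we may take $Y=X(s)$. Put $\tilde x=x+cs\e_1$, $\varrho=|\tilde x|-\tilde x_1\ge0$ and $\zeta=x_1-Y$. Then $|\tilde x|-R(s)=\varrho+\zeta$. From $|g(u)|\le C\min\{1,|u|^2\}$ and $2\gamma=\frac32\eta$,
\[
|F|\le Ce^{\eta Y+\eta\zeta}\min\{1,e^{-\frac32\eta(\varrho+\zeta)}\}\le Ce^{\eta Y}e^{-\eta\varrho-\eta|\varrho+\zeta|/2}\le Ce^{\eta Y}e^{-\eta(\varrho+|\zeta|)/2}.
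\]
Finally, $|y|^2=\varrho(\varrho+2\zeta+2R(s))$ and \eqref{e:apriori} give $|y|\le C(1+\varrho+|\zeta|)\sqrt{1+s}$.
\end{proof}

Since $\e$ is arbitrary, it suffices to evaluate $w$ on the axis $y=0$. There we define the early part of Duhamel's formula,
\[
\wE(x_1,t)=\Big[G(t)*w_0+\int_0^{t/2}G(t-s)*F(s)\,ds\Big](x_1,0).
\]

\begin{lemma}\label{l:late}
Let $t\ge2$ and suppose $X\le Y+b$ on $[t/2,t]$. Then for all $z\ge0$ and all $\e$,
\[
\big|e^{\eta z}u\big((ct+Y+z)\e,t\big)-e^{-\eta Y}S_Y\wE(z,t)\big|\le C_b .
\]
\end{lemma}

\begin{proof}
Since $|w|\le Me^{\eta x_1}$, we have $S_Yw(z)=w(Y+z)+\rmO(e^{\eta Y})$. For $s\in[t/2,t]$, Lemma~\ref{l:source} gives $|F|\le C_be^{\eta Y-\delta|x_1-Y|}$. So $|S_Y(w-\wE)|\le C_be^{\eta Y}$ by \eqref{e:H2}.
\end{proof}

\begin{lemma}[Steep limits]\label{l:limit}
Let $u_n$ be admissible, $t_n\to\infty$ and $Y_n=X_n(t_n)\in\R$. Suppose that $X_n\le Y_n+b$ on $[t_n/4,t_n]$, and that
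\begin{equation}\label{e:negl}
e^{-\eta Y_n}|S_{Y_n}\wE_n(z,t)|\le\delta_n\jb z^3\quad\text{for all }z\ge0,\ t\in[t_n/2,t_n]\text{ and }\e,
\end{equation}
where $\delta_n\to0$. Then there are $x_n$ with $|x_n|=R_n(t_n)+\rmO(1)$ such that a subsequence of $u_n(x_n+\cdot,t_n+\cdot)$ converges locally uniformly to a steep front.
\end{lemma}

\begin{proof}
Put $z=|x|-ct-Y_n$. Lemma~\ref{l:late} for $z\geq0$ and boundedness for $z\le0$ give
\begin{equation}\label{e:tail}
|u_n(x,t)|\le e^{-\eta z}(C+\delta_n\jb z^3),\qquad t_n/2\le t\le t_n .
\end{equation}
By the definition of $R_n$, there is $x_n$ with $e^{\gamma z_n}|u_n(x_n,t_n)|\ge\frac12$, where $z_n=|x_n|-R_n(t_n)$. The bound $|u_n|\le M$ keeps $z_n$ bounded below. Since $\gamma<\eta$, estimate \eqref{e:tail} keeps it bounded above. Thus $|u_n(x_n,t_n)|\ge\delta$.

Write $x_n=|x_n|\e^n$ with $|\e^n|=1$. Along a subsequence, $\e^n\to\e$ and the translates converge to a bounded entire solution $U$ with $U(0,0)\ne0$. At the point $(x_n+x,t_n+t)$ we have $z\ge z_n+x\cdot\e^n-ct$. Passing to the limit in \eqref{e:tail} gives $|U|\le Ce^{-\eta(x\cdot\e-ct)}$ for $t\le0$.
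\end{proof}

\subsection{The contribution of the distant past}

We combine data and source into the vector measures
\[
d\mathsf F_j(x,s)=\overline{E_j(x_1,s)}\,\big(w_0(x)\,dx\,\delta_0(ds)+F(x,s)\,dx\,ds\big)
\]
on $\R^N\times[0,\infty)$, where $\delta_0$ is the Dirac mass. The amplitudes are defined by
\begin{equation}\label{e:a}
a_j(\e)=2\int(B_j-x_1A_j)\,d\mathsf F_j .
\end{equation}

\begin{lemma}\label{l:early}
Suppose $e^{\eta X(t)}\le C(1+t)^{-q}$. Then $a_j$ is uniformly bounded and continuous in $\e$, with values in $\Rg P_j$, and
\begin{equation}\label{e:mass}
P_j\int d\mathsf F_j=0 .
\end{equation}
For $t\ge2$, $z\ge0$ and $Y\in\R$,
\begin{equation}\label{e:early}
t^pS_Y\wE(z,t)=z\sum_ja_jE_j(Y+z,t)+\rmO\big(1+t^{-\theta}(z+|Y|)^3\big).
\end{equation}
\end{lemma}

\begin{proof}
Note that $q-\frac{N-1}2=\frac54$ and $\theta<\frac18$. By \eqref{e:data} and Lemma~\ref{l:source},
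\begin{equation}\label{e:moment}
\int\jb{x_1}(1+|x|^2+s)^\theta\,|d\mathsf F_j|\le C+C\int_0^\infty(1+s)^{\theta-5/4}\log^2(2+s)\,ds\le C .
\end{equation}
So \eqref{e:a} converges, with tails that are small uniformly in $\e$. In the original coordinates its integrand is continuous in $\e$, and hence so is $a_j$. By Lemma~\ref{l:green},
\[
\wE=\sum_jE_jb_j+\rmO(e^{-\delta t}),\qquad b_j(x_1,t)=\int_{s\le t/2}G_j(x_1\e_1-x',t-s)\,d\mathsf F_j(x',s).
\]

To prove \eqref{e:mass}, let $t\to\infty$ with $|x_1+t^{1/4}|\le1$. Dominated convergence gives $t^{N/2}b_j\to\Gamma_j(0)P_j\int d\mathsf F_j$, uniformly for such $x_1$. Next, $\int\sup_{x_1}|G(x,\tau)|\,dy\le C\tau^{-1/2}$ for all $\tau>0$, and $\int\sup_y|F(x,s)|\,dx_1\le Ct^{-q}$ for $s\geq t/2$. Hence $|w-\wE|\le Ct^{1/2-q}=\rmo(t^{-N/2})$. Finally $|w|\le Me^{\eta x_1}=\rmo(t^{-N/2})$. So $\sum_jE_j\Gamma_j(0)P_j\int d\mathsf F_j$ tends to zero uniformly on these intervals, and \eqref{e:indep} gives \eqref{e:mass}. Together with \eqref{e:B}, this shows that $(I-P_j)a_j=0$.

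For \eqref{e:early}, compute $t^p\partial_1b_j$ from \eqref{e:dG}. In the integrand, replace $(t/(t-s))^p\mathcal A_j$ by $A_j$, and $(t/(t-s))^p\mathcal B_j$ by $B_j$. These functions are bounded and Lipschitz in the scaled variables, so the error is at most
\[
C\jb{x_1}\jb{x_1'}\min\Big\{1,\frac{\jb{x_1}+|x'|+\sqrt s}{\sqrt t}\Big\}\le Ct^{-\theta}\jb{x_1}^2\jb{x_1'}(1+|x'|^2+s)^\theta .
\]
By \eqref{e:moment}, its integral is $\rmO(t^{-\theta}\jb{x_1}^2)$, as is the cost of extending the integration to $s>t/2$. The term $x_1A_j\int d\mathsf F_j$ vanishes by \eqref{e:mass}. Thus
\[
t^p\partial_1b_j(x_1,t)=\tfrac12a_j+\rmO(t^{-\theta}\jb{x_1}^2).
\]
Integrate over $[Y-z-r_l,Y+z]$ and use \eqref{e:S} and \eqref{e:interp}.
\end{proof}

\subsection{Record times --- proofs of Propositions \ref{p:delay}, \ref{p:edge} and \ref{p:fast}}

\begin{proof}[Proof of Proposition~\ref{p:delay}]
\emph{Step 1: failure of \eqref{e:first} implies (b).} Suppose that
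\[
\Lambda(u,t)=\frac{e^{\eta X(t)}(1+t)^q}{\epsilon\,\ell^{1/2}}
\]
is unbounded. By \eqref{e:apriori}, it is uniformly bounded on bounded time intervals. So we can choose $u_n$ and $t_n\to\infty$ with $\Lambda_n=\Lambda(u_n,t_n)\to\infty$ and $\Lambda(u_n,s)\le2\Lambda_n$ for $s\le t_n$. With $Y_n=X_n(t_n)$, this says that
\[
X_n(s)\le Y_n(s):=Y_n+\frac1\eta\log\Big[2\Big(\frac{1+t_n}{1+s}\Big)^q\Big],\qquad 0\le s\le t_n .
\]
In particular $X_n\le Y_n+C$ on $[t_n/4,t_n]$. We now verify \eqref{e:negl}. Let $t\in[t_n/2,t_n]$.

Since $0\le Y_n(s)-Y_n\le C\log t_n$, Lemma~\ref{l:source} gives
\[
\int\jb{x_1-Y_n}|F_n(x,s)|\,dx\le Ce^{\eta Y_n}\,t_n^q\,(1+s)^{-5/4}\log t_n .
\]
By \eqref{e:H1}, the source contributes at most $C\jb z^2t_n^{-1/4}\log t_n$ to the left side of \eqref{e:negl}.

For the data, let $\epsilon,\ell$ refer to $u_n$. The definition of $\Lambda_n$ gives $|Y_n|\le C(\ell+\log t_n)\log\Lambda_n$. Using $\min\{1,\ell t^{-1/2}\}\le\ell^{1/2}t^{-1/4}$, we find
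\[
\min\{1,\jb{x_1-Y_n}t^{-1/2}\}\le C\jb{x_1}\,\ell^{1/2}t_n^{-1/4}\log\Lambda_n .
\]
Since $\frac{N+1}2+\frac14=q$, estimates \eqref{e:H1} and \eqref{e:data} show that the data contribute at most
\[
C\jb z^2e^{-\eta Y_n}\epsilon\,\ell^{1/2}t_n^{-q}\log\Lambda_n\le C\jb z^2\Lambda_n^{-1}\log\Lambda_n .
\]
Thus \eqref{e:negl} holds, and Lemma~\ref{l:limit} produces a steep front.

\emph{Step 2: if \eqref{e:first} holds, failure of \eqref{e:second} implies (b).} Choose record times in the same way for $\Lambda(u,t)=e^{\eta X(t)}(1+t)^p$. Again $X_n\le Y_n+C$ on $[t_n/4,t_n]$. From $\Lambda_n\ge1$ and \eqref{e:first} we get $|Y_n|\le C\log t_n$. Lemma~\ref{l:early} applies, and \eqref{e:early} bounds the left side of \eqref{e:negl} by $C\jb z^3/\Lambda_n$. Lemma~\ref{l:limit} again produces a steep front.

For a single solution, both steps give $e^{\eta Y_n}t_n^p\to\infty$, that is, $|x_n|-\sigma(t_n)\to\infty$.
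\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:edge}]
Take $Y=\sigma(t)-ct$, so that $e^{-\eta Y}=t^p$ and $E_j(Y+z,t)=e^{i(k_jz+\vartheta_j(t))}$. By \eqref{e:second}, $X\le Y+C$ on $[t/2,t]$. Combine Lemmas~\ref{l:late} and~\ref{l:early}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fast}]
Let $b=c'-c$. Since $X(t)-bt$ is unbounded above, we can choose $t_n\to\infty$ such that $Y_n=X(t_n)\ge bt_n$ and
\[
X(s)\le Y_n(s):=Y_n+1-b(t_n-s),\qquad s\le t_n .
\]
Since $\|G(t)\|_{L^1}\le C$, for $t\le t_n$ we have $|\wE|\le C+C\int_0^{t/2}e^{\eta Y_n(s)}ds=\rmo(e^{\eta Y_n})$. Lemma~\ref{l:limit} gives alternative (ii).

Choose $T$ with $\|G(T)\|_{L^1}<e^{\eta bT/2}$. The same inequality holds for $e^{\delta'x_1}G(T)$ if $\delta'>0$ is small. By the semigroup property, $\|e^{\delta'x_1}G(t)\|_{L^1}\le Ce^{\eta bt/2}$ for all $t$. Let $\eta'=\eta+\delta'$. For small $\delta'$, Lemma~\ref{l:source} gives $e^{\delta'x_1}|F(x,s)|\le Ce^{\eta'Y_n(s)}$. Duhamel's formula then yields
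\[
|u(x+ct\e_1,t)|\le Ce^{-\eta x_1}+Ce^{-\eta'(x_1-Y_n(t))},\qquad t\le t_n .
\]
Use this in the direction of $x_n$ and translate by $(x_n,t_n)$. The first term disappears in the limit because $Y_n\to\infty$, and the second gives \eqref{e:pushed}.
\end{proof}

\section{Nonvanishing of the amplitudes --- proof of Theorem \ref{t:select}}\label{s:amp}

A steep front in Proposition~\ref{p:delay}(b) would take values in $\mathcal K$. So \eqref{e:first}, \eqref{e:second} and \eqref{e:edge} hold uniformly on $\mathcal U$. Split \eqref{e:a} as $a_j=a_j^{\rm lin}+a_j^{\rm nl}$, the contributions of $w_0$ and of $F$. By \eqref{e:data}, $a_j^{\rm lin}$ is a bounded linear map from $\mathcal X$ to $C(S^{N-1})$. Nearby solutions may separate exponentially fast, but $a_j^{\rm nl}$ still has a logarithmic modulus of continuity, even in the unweighted norm.

\begin{lemma}\label{l:cont}
If $u_0,\tilde u_0\in\mathcal U$ and $\sup|u_0-\tilde u_0|\le e^{-T}$ with $T\ge2$, then $|a_j^{\rm nl}-\tilde a_j^{\rm nl}|\le CT^{-1/2}\log T$.
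\end{lemma}

\begin{proof}
By Gronwall's inequality there is $b>0$ such that $|u-\tilde u|\le Ce^{-T/2}$ for $s\le bT$. For these times $|F-\tilde F|\le Ce^{\eta x_1-T/2}$. By Lemma~\ref{l:source} with $Y$ constant, also $|F-\tilde F|\le C\exp(-\delta|x_1|-\delta|y|/\sqrt{1+s})$. A geometric mean of the two bounds, with a small exponent on the first, shows that these times contribute $\rmO(e^{-\delta T})$. By \eqref{e:second} and Lemma~\ref{l:source}, later times contribute at most $C\int_{bT}^\infty(1+s)^{-3/2}\log(2+s)\,ds$.
\end{proof}

This proves part (a).

\paragraph{Generic data.} The set in part (b) is open by (a), since the measure of $\{|a_j|\le\tau\}$ decreases to that of $\{a_j=0\}$ as $\tau\downarrow0$. For density we add a distant shell to the data. Choose $\mathbf b\in\F^d$ with $P_j\mathbf b\ne0$, and a nonzero continuous $\chi\ge0$ supported in $[1,2]$. Let
\[
\psi_\rho(x)=\rho^{-(N+3)/2}e^{-\eta|x|}\cos(k_j|x|)\,\chi(|x|/\rho)\,\mathbf b .
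\]
For large $\rho$ we have $\|\psi_\rho\|\le C\rho^\mu$ and $\sup|\psi_\rho|\le e^{-\eta\rho}$. By Laplace's method,
\[
\int_{|x|=r}x_1e^{-\nu_jx_1}\,dS=\Big(\frac{2\pi}{-\nu_j}\Big)^{\frac{N-1}2}r^{\frac{N+1}2}e^{-\nu_jr}\big(1+\rmO(r^{-1})\big).
\]
The function $e^{-ik_jr}\cos(k_jr)$ has nonzero mean, and the term of $a_j^{\rm lin}(\psi_\rho)$ containing $B_j$ is $\rmO(\rho^{-1})$. So $a_j^{\rm lin}(\psi_\rho)$, which is independent of $\e$, converges as $\rho\to\infty$ to a nonzero multiple $\mathbf v$ of $P_j\mathbf b$.

Fix $u_0\in\mathcal U$ and $\mu<\mu'<\frac12$. For $0\le\tau\le1$, the data $u_0^\tau=u_0+\tau\rho^{-\mu'}\psi_\rho$ tend to $u_0$ in $\mathcal X$. By Lemma~\ref{l:cont} with $T=\eta\rho$,
\[
a_j(\e;u_0^\tau)=a_j(\e;u_0)+\rho^{-\mu'}\big(\tau\mathbf v+\rmo(1)\big),
\]
uniformly in $\e$ and $\tau$. Given $n$, the zero sets belonging to $\tau=\frac1n,\frac2n,\dots,1$ are therefore pairwise disjoint for large $\rho$. One of them has measure at most $|S^{N-1}|/n$. This proves (b).

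\paragraph{Small data.} Let $u_0=\epsilon\psi$ and $l=|\log\epsilon|/\eta$. By \eqref{e:mass}, we may replace $x_1$ by $x_1+l$ in \eqref{e:a}. The data then contribute
\[
-2l\epsilon A_j\int e^{-\nu_jx_1}\psi\,dx+\rmO(\epsilon).
\]
By \eqref{e:first}, Lemma~\ref{l:source} applies with $e^{\eta Y}=C\epsilon l^{1/2}(1+s)^{-q}$, and then $|Y+l|\le C\log(l(2+s))$. So the source contributes at most
\[
C\epsilon l^{1/2}\int_0^\infty(1+s)^{-5/4}\log(l(2+s))\,ds=\rmo(\epsilon l).
\]
This proves (c), with $C_j=\Gamma_j(0)/(\eta D_j)$. \qed

\section{Excluding steep fronts}\label{s:liou}

\subsection{Representation and robustness}

Let $Z$ be a bounded solution of $Z_t=LZ+F$ for $t\le0$, with $|F|\le Ce^{-\delta|x_1|}$. By \eqref{e:dG}, $\|\partial_1G_j(T)\|_{L^1}\le CT^{-1/2}$. So \eqref{e:S} gives $|S_Y[G(T)*Z(t-T)]|\le C\jb zT^{-1/2}$. Letting $T\to\infty$ in Duhamel's formula, we obtain
\begin{equation}\label{e:rep}
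S_YZ(z,y,t)=\int_0^\infty\!\!\int H(z,x_1'-Y,y-y',\tau)F(x',t-\tau)\,dx'\,d\tau .
\end{equation}

\begin{prop}[Robustness]\label{p:robust}
Suppose \eqref{e:main} has no steep front with values in the compact set $\mathcal K$. Then there is $\epsilon_0>0$ with the following property. If $|\tilde g(u)-g(u)|\le\epsilon_0|u|^2$ on the $\epsilon_0$-neighborhood of $\mathcal K$, then the equation with nonlinearity $\tilde g$ has no steep front with values in that neighborhood.
\end{prop}

\begin{proof}
Otherwise take such fronts $U_n$, in direction $\e_1$, for $\epsilon_0=1/n$. Put $V_n(x,t)=U_n(x+ct\e_1,t)$. The supremum of $e^{\gamma x_1}|V_n|$ over $t\le0$ is finite and positive. After translations we may assume that it is at most one, and that $e^{\gamma z_n}|V_n(z_n\e_1,0)|\ge\frac12$ for some $z_n$. Then $Z_n=e^{\eta x_1}V_n$ has a source with $|F_n|\le Ce^{-\eta|x_1|/2}$, uniformly in $n$. By \eqref{e:rep} with $Y=0$ and \eqref{e:H2}, $|Z_n|\le C$ for $t\le0$, uniformly in $n$. As in Lemma~\ref{l:limit}, the $z_n$ are bounded. A subsequence of $U_n$ then converges to a steep front of \eqref{e:main} with values in $\mathcal K$, a contradiction.
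\end{proof}

\subsection{A Liouville theorem for dissipative nonlinearities}

\begin{prop}\label{p:liou}
Let $d=1$ and assume Hypothesis~\ref{h:lin}. Suppose $Z_t=LZ+F$ for $t\le0$, with
\[
|Z|\le C\min\{1,e^{\eta x_1}\},\qquad |F|\le Ce^{-\delta|x_1|},\qquad \Re(F\bar Z)\le-\delta|F|^2 .
\]
Then $Z\equiv0$.
\end{prop}

\begin{proof}
\emph{Step 1: a local energy inequality.} Let $\rho$ be large, $\psi=\jb{(x_1,y-y_0)/\rho}$ and $v=e^{-\psi}Z$. Norms and inner products in this step are those of $L^2(\R^N)$ unless indicated. By the Leibniz rule,
\[
e^{-\psi}Le^{\psi}=L+\sum_{l=1}^N(\partial_l\psi)L_l+L' .
\]
Here $L_l$ has symbol $-i\partial_{\xi_l}L(\xi)$, and $L'$ has order at most $2m-2$, with coefficients that are $\rmO(\rho^{-2})$ together with their derivatives. By Lemma~\ref{l:symbol}, the function $-\Re L(\xi)\geq0$ vanishes only at the points $k_j\e_1$. It is nondegenerate there, and $\nabla L$ vanishes there. Hence
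\[
\jb\xi^{-2m}|\nabla L(\xi)|^2\le-C\Re L(\xi),\qquad \jb\xi^{2m}\le C(1-\Re L(\xi)).
\]
With $\mathcal Q=-\Re(Lv,v)$, these give $\|L_lv\|_{H^{-m}}^2\le C\mathcal Q$ and $\|v\|_{H^m}^2\le C(\mathcal Q+\|v\|^2)$. Therefore
\[
\Re(e^{-\psi}Le^\psi v,v)\le-\mathcal Q+C\rho^{-1}\mathcal Q^{1/2}\|v\|_{H^m}+C\rho^{-2}\|v\|_{H^m}^2\le C\rho^{-2}\|v\|^2 .
\]
It follows that $\frac{d}{dt}\|v\|^2+2\delta\|e^{-\psi}F\|^2\le C\rho^{-2}\|v\|^2$. Using a cutoff in time, we get for $t_0\le0$
\begin{equation}\label{e:cacc}
\int_{t_0-\rho^2}^{t_0}\|e^{-\psi}F\|^2dt\le C\rho^{-2}\int_{t_0-2\rho^2}^{t_0}\|e^{-\psi}Z\|^2dt .
\end{equation}

\emph{Step 2: absorption.} For functions of $(y,t)$, let $[\,\cdot\,]_\rho$ be the supremum of the $L^2$ norms over all cylinders $\{|y-y_0|<\rho,\ t_0-\rho^2<t<t_0\}$ with $t_0\le0$. Set
\[
\mathcal Z(\rho)=\sup_{x_1}\,[Z(x_1,\cdot)]_\rho<\infty,\qquad b=\rho^{1/20},\qquad f(y,t)=\Big(\int_{-b}^b|F|^2dx_1\Big)^{1/2}.
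\]
The integral on the right of \eqref{e:cacc} is at most $C\rho\,\mathcal Z(\rho)^2$. So $[f]_\rho\le C\rho^{-1/2}\mathcal Z(\rho)$.

For $x_1\le-b$ we have $|Z|\le Ce^{-\eta b}$. For $x_1=-b+z$ with $z\ge0$, formula \eqref{e:rep} with $Y=-b$ and \eqref{e:H2} give
\[
|Z(x_1,\cdot)|\le Ce^{-\delta b}+Cb^6\,\Omega_z*f .
\]
The convolution is in $(y,t)$ and involves only past times. By Minkowski's inequality,
\[
\mathcal Z(\rho)\le C\rho^{(N+1)/2}e^{-\delta b}+Cb^6\rho^{-1/2}\mathcal Z(\rho).
\]
Since $b^6\rho^{-1/2}=\rho^{-1/5}$, we conclude that $\mathcal Z(\rho)\to0$ as $\rho\to\infty$. But $\mathcal Z$ is nondecreasing, so $Z\equiv0$.
\end{proof}

\subsection{The Ginzburg--Landau equation --- proof of Theorem \ref{t:cgl}}

\paragraph{Boundedness.} Such bounds are well known \cite{Mielke}, and we include the short argument. Our assumptions allow us to choose $r>\max\{2,N\}$ with $|\beta_1|(r-2)<2\sqrt{r-1}$. Writing $\bar u\nabla u/|u|=\mathbf p+i\mathbf q$,
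\[
\Re\big[(1+i\beta_1)\nabla u\cdot\nabla(|u|^{r-2}\bar u)\big]=|u|^{r-2}\big[(r-1)|\mathbf p|^2+|\mathbf q|^2-\beta_1(r-2)\mathbf p\cdot\mathbf q\big]\ge\delta|u|^{r-2}|\nabla u|^2 .
\]
With $\phi=e^{-\jb{x-x_0}}$, integration by parts and Young's inequality give
\[
\frac d{dt}\int\phi|u|^r\le\int\phi\,(C|u|^r-r|u|^{r+2})\le C-\int\phi|u|^r .
\]
So $u$ is bounded in $L^r$ on unit balls, uniformly in their centers, in $t$, and for data in a ball of $\mathcal X$. Suppose $\sup|u|$ first reaches a large value $S$ at time $t$. Duhamel's formula over the preceding interval of length $\min\{t,\delta S^{-2}\}$ gives $S\le C\sup|u_0|+CS^{N/r}+S/2$. Since $r>N$, this bounds $S$.

\paragraph{No steep fronts.} On bounded sets, $g(u)=-(1+i\beta_3)|u|^2u$ satisfies $\Re(g(u)\bar u)=-|u|^4\le-\delta|g(u)|^2$. If $U$ were a steep front in direction $\e_1$, Proposition~\ref{p:liou} would apply to $Z=e^{\eta x_1}U(x+ct\e_1,t)$. Then $U=0$ for $t\le0$, and hence for all $t$. This proves the first part of the theorem.

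\paragraph{Convergence.} For $|\beta_3|<\sqrt3$ the map $-g$ is monotone, a property used in \cite{OY}. Indeed, its real derivative satisfies
\[
\Re\big(\bar h\,g'(u)h\big)=-\Re\big[(1+i\beta_3)(2|u|^2|h|^2+u^2\bar h^2)\big]\le-\Big(2-\sqrt{1+\beta_3^2}\Big)|u|^2|h|^2 .
\]
Integrating along segments and using $|g'(u)|\le C|u|^2$, we obtain on bounded sets
\begin{equation}\label{e:mono}
\Re\big[(g(u)-g(\tilde u))\overline{(u-\tilde u)}\big]\le-\delta|g(u)-g(\tilde u)|^2 .
\end{equation}

Call a bounded entire solution $U$ \emph{critical} if $V(x,t)=e^{-i\omega t}U(x+ct\e_1,t)$ satisfies $|e^{-\nu x_1}V-x_1|\le C$ for all $x_1\ge0$, $y$ and $t$. For two critical solutions, $Z=e^{\eta x_1}(U-\tilde U)(x+ct\e_1,t)$ is bounded, and its source is $\rmO(e^{-\eta|x_1|/2})$. By \eqref{e:mono} and Proposition~\ref{p:liou}, $U=\tilde U$. By gauge invariance, translating $V$ in $(y,t)$ gives another critical solution. So $V=Q(x_1)$.

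Now let $t_n\to\infty$ and $\e^n\to\e$ with $a(\e)\ne0$. Choose orthogonal maps with $O_n\e_1=\e^n$, and set
\[
U_n(x,t)=e^{-i(\vartheta(t_n)+\varphi(\e^n))}\,u\big((\sigma(t_n)+x_\infty(\e^n))\e^n+O_nx,\ t_n+t\big).
\]
Evaluate $U_n$ at $(x+ct\e_1,t)$, with $(x,t)$ fixed. The spatial argument of $u$ has modulus $\sigma(t_n+t)+x_\infty(\e)+x_1+\rmo(1)$ and direction $\e+\rmo(1)$. Also $\vartheta(t_n+t)-\vartheta(t_n)\to\omega t$. By \eqref{e:edge}, every subsequential limit of $U_n$ is critical. A critical solution therefore exists, since Theorem~\ref{t:select}(b) supplies data with $a\not\equiv0$. By uniqueness, the whole sequence converges to it. This gives the stated convergence locally uniformly in $z$, and $R\le\sigma+C$ controls large $z$. \qed

\begin{remark}
The Swift--Hohenberg equation $u_t=-(1+\Delta)^2u+\lambda u+bu^2-u^3$, with $\lambda>0$ and $N=2,3$, can be treated in the same way. Let $4\eta^2+24\eta^4=\lambda$ and $c=8\eta+32\eta^3$. Then $\Re L(k\e_1)=-(k^2-1-3\eta^2)^2$, and the imaginary part is stationary at its zeros, so Hypothesis~\ref{h:lin} holds. The boundedness argument works with $r=2$, with $S^{N/4}$ in place of $S^{N/r}$, uniformly for $|b|\le1$. By Propositions~\ref{p:liou} and~\ref{p:robust}, Theorem~\ref{t:select} applies on any given ball of $\mathcal X$ when $|b|$ is small enough.
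\end{remark}

\subsection{The tumor model --- proof of Theorem \ref{t:tumor}}

The triangle $\mathcal K=\{u,v\ge0,\ u+v\le1\}$ is invariant for the kinetics of \eqref{e:tumor}. The diffusivities are equal, so it is invariant for \eqref{e:tumor} as well. The Jacobian at the origin has the distinct eigenvalues $1$ and $(1-\alpha)/\varepsilon$. Hence Hypothesis~\ref{h:lin} holds with $J=1$, $k_1=\omega_1=0$ and $c=2\eta$, where $\eta^2$ is the larger eigenvalue.

Let $(U,V)$ be a steep front in $\mathcal K$, in direction $\e_1$. Then $Z=e^{\eta x_1}U(x+ct\e_1,t)$ is a bounded nonnegative subsolution of the heat equation for $t\le0$, and $Z\le e^{-\eta b}$ at $x_1=-b$. Comparison on $\{x_1>-b\}$, starting at time $t-T$, gives
\[
Z(x,t)\le e^{-\eta b}+C(x_1+b)T^{-1/2}.
\]
Letting $T\to\infty$ and then $b\to\infty$ shows that $U\equiv0$. The same argument now applies to $V$. So there are no steep fronts in $\mathcal K$, and Theorem~\ref{t:dich}(i) holds.

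It remains to show that $a_1(\e)\ne0$ for every $\e$. Let $\phi=u$ if $\eta=1$, and $\phi=v$ otherwise. Then $\phi>0$ for $t>0$, and
\[
\phi_t\ge\Delta\phi+\eta^2\phi-\varepsilon^{-1}(u+v)\phi .
\]
On $\{x\cdot\e\ge ct\}$, the bound $R\le\sigma+C$ gives $u+v\le Ct^{-3p/4}$. This is integrable on $[1,\infty)$, since $p\ge\frac32$. So $e^{\eta x_1}\phi(x+ct\e_1,t)$ dominates a positive solution of the Dirichlet heat equation on $\{x_1>0,\ t>1\}$. It is therefore at least $\delta x_1t^{-p}$ for $y=0$, $0\le x_1\le\sqrt t$ and $t\ge2$. At $z=t^{\mu/12}$, the left side of \eqref{e:edge} is then unbounded as $t\to\infty$, while the error term is bounded. Hence $a_1(\e)\ne0$. \qed

\section{Discussion}\label{s:disc}

We have shown that the logarithmic delay and the leading edge of a pulled front follow from boundedness, linear marginal stability, and the absence of steep fronts. The last condition is a global, nonlinear counterpart of the spectral condition in \cite{AS,Av}, which excludes unstable eigenvalues and a resonance at zero for one traveling front. The two approaches are complementary. The spectral approach identifies the profile, and it applies to a pulled front even when a pushed front coexists with it. Ours applies to large data, to higher dimensions, and to fronts with no profile.

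Several questions remain open. We do not know when the steep front in Theorem~\ref{t:dich}(ii) can be taken to be a traveling or time-periodic wave. We have not proved the correction of order $t^{-1/2}$ predicted in \cite{SSES}, which for chaotic fronts seems to require control of time averages at the interface. Finally, Hypothesis~\ref{h:lin} excludes systems whose essential spectrum cannot be stabilized by a single exponential weight, where resonant interactions may set the speed \cite{FHS}.

\end{document}
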